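# The sharp higher-order isoperimetric inequality for $k$-convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among all $k$-convex domains in $\mathbb R^n$ of given volume, the ball uniquely minimizes the total $k$-th mean curvature, for $1\le k\le n-2$. No star-shapedness, $(k+1)$-convexity or topological condition is assumed. We also prove the other Alexandrov–Fenchel inequalities for $k$-convex domains that admit a global subsolution, and deduce the Faber–Krahn inequality for the $k$-Hessian eigenvalue on star-shaped domains.

## 1. Introduction

Let $n\ge3$. A *domain* is a nonempty bounded open set $\Omega\subset\mathbb R^n$ with $C^\infty$ boundary, not necessarily connected. Let $\kappa$ be the vector of principal curvatures of $\partial\Omega$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$, with $\Gamma_0$ the whole space. The domain is *$k$-convex* if $\kappa\in\overline\Gamma_k$ everywhere, and *strictly $k$-convex* if $\kappa\in\Gamma_k$ everywhere. For $0\le j\le n-2$ put
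$$\omega_j=\binom{n-1}{j}|S^{n-1}|,\qquad I_j(\Omega)=\frac1{\omega_j}\int_{\partial\Omega}\sigma_j(\kappa),\qquad r_j=I_j^{\frac1{n-1-j}},\qquad r_{-1}=\Big(\frac{|\Omega|}{|B_1|}\Big)^{\frac1n}.$$
Convex domains satisfy the Alexandrov–Fenchel inequalities
$$r_l(\Omega)\le r_k(\Omega),\qquad -1\le l<k\le n-2.\tag{1.1}$$
It is a long-standing problem whether (1.1) holds for every $k$-convex domain. Trudinger [T1] proposed a proof in 1994, but it is incomplete; see [GL]. The case $l=-1$ is called the higher-order isoperimetric inequality.

### Previous results

- Guan and Li [GL] proved (1.1) for star-shaped $k$-convex domains. There are recent extensions to spiral-star-shaped domains [P1] and to a class of axisymmetric hypersurfaces [P2]. A potential-theoretic approach is developed in [P3], with potentials constructed on star-shaped domains in [WY].
- For $l=-1$, Chang and Wang [CW2] (for $k=1,2$) and Qiu [Q] (for all $k$) proved (1.1) for **$(k+1)$-convex** domains. Under that hypothesis, [CW1] gives the other cases with non-sharp constants.
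- For $k=1$, the case $l=-1$ is a theorem of Agostiniani, Fogagnolo and Mazzieri [AFM]. The case $l=0$ holds for outward-minimizing domains, by an argument of Huisken (see [FS, AFM]). It was very recently proved for all mean-convex domains in $\mathbb R^3$ [P5, FM, P6].
- The case $(l,k)=(n-3,n-2)$ is proved in [P4] when $\partial\Omega$ is a sphere topologically.

To my knowledge, the case $l=-1$ was open for general $k$-convex domains for every $2\le k\le n-2$. We settle it.

### Results

Let $\sigma_k^+$ equal $\sigma_k$ on $\Gamma_k$ and $0$ elsewhere. This function is continuous. Define $I_k^+$ as $I_k$, with $\sigma_k^+$ in place of $\sigma_k$.

**Theorem 1.** *Let $1\le k\le n-2$. Every domain $\Omega\subset\mathbb R^n$ satisfies*
$$\int_{\partial\Omega}\sigma_k^+(\kappa)\ \ge\ \binom{n-1}{k}|S^{n-1}|\Big(\frac{|\Omega|}{|B_1|}\Big)^{\frac{n-1-k}{n}},$$
*with equality exactly for balls. In particular, $r_{-1}(\Omega)\le r_k(\Omega)$ for every $k$-convex domain.*

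The inequality follows from a version of the whole chain (1.1) for arbitrary compact sets $K$. Define
$$Q_j(K)=\inf\{I_j^+(\Omega):\Omega\supset K\text{ a domain}\},\qquad \rho_j(K)=Q_j(K)^{\frac1{n-1-j}}.$$

**Theorem 2.** *For every compact $K\subset\mathbb R^n$,*
$$(|K|/|B_1|)^{1/n}\le\rho_0(K)\le\rho_1(K)\le\dots\le\rho_{n-2}(K).$$

A continuous function is *$j$-convex* if its mollifications have Hessians with eigenvalues in $\overline\Gamma_j$. This property is local and is preserved by maxima [TW]. An *entire $j$-convex defining function* of $\Omega$ is a $j$-convex function $v$ on $\mathbb R^n$ such that $\Omega=\{v<0\}$ and $v$ is smooth with $Dv\neq0$ near $\partial\Omega$.

**Theorem 3.** *Let $0\le l<k\le n-2$ and let $\Omega$ be $k$-convex. Suppose that $\Omega$ has an entire $(l+2)$-convex defining function, or that $l=0$ and $\Omega$ is outward-minimizing. Then $r_l(\Omega)\le r_k(\Omega)$.*

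Here outward-minimizing means that no larger domain has smaller perimeter. Star-shaped will mean that the boundary is a smooth radial graph. Strictly $k$-convex star-shaped domains satisfy the hypothesis of Theorem 3 (Lemma 6.1).

For the last result, recall Wang's theorem [W]. On a connected strictly $(k-1)$-convex domain there is a unique $\lambda_k(\Omega)>0$ for which
$$\sigma_k(D^2u)=\lambda_k(\Omega)|u|^k\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$
has a negative $k$-convex solution $u\in C^\infty(\Omega)\cap C^{1,1}(\overline\Omega)$. The solution is unique up to a positive factor.

**Theorem 4.** *Let $2\le k\le n-1$ and let $\Omega$ be star-shaped and strictly $(k-1)$-convex. Then $\lambda_k(\Omega)\ge\lambda_k(B)$, where $B$ is a ball with $I_{k-2}(B)=I_{k-2}(\Omega)$.*

This was known when the eigenfunction has convex level sets [Ga]; see [P7] for recent results on that property. The symmetrization on non-convex domains in [T2] relies on [T1].

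We do not prove (1.1) with $l\ge0$ for arbitrary $k$-convex domains.

### Method

Li and Xiao [LX] solve a Hessian equation outside a non-convex set by working between the set and a large ellipsoid. They control the solution with a subsolution glued from a high power of the gauge function and a symmetric far-field function. Only the inner piece needs star-shapedness.

Our construction resembles this scheme, but has an obstacle in place of the inner boundary condition. A radial subsolution then suffices for existence. The solution may detach from $\partial\Omega$, but this only helps in Theorem 1. The glued subsolution of [LX] returns in Theorems 3 and 4, where it shows that nothing is lost by detaching.

Our equation is the elliptic regularization, in the sense of Huisken and Ilmanen [HI], of the flow with speed $\sigma_{k-1}/\sigma_k$ used in [GL]. A refined Newton inequality recovers the monotonicity of [GL], up to terms that integration by parts shows to be small. No regularity of a limiting flow is needed.

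## 2. Preliminaries

In Sections 2–5 we fix $1\le k\le n-2$ and put
$$F=\frac{\sigma_k}{\sigma_{k-1}},\qquad \gamma=\frac{k(n-1-k)}{(k+1)(n-k)}\in(0,1),\qquad \alpha=(k+1)\gamma .$$

### 2.1. Algebra

For an $n\times n$ matrix $A$, let $T_0=I$ and $T_j=\sigma_j(A)I-AT_{j-1}$. Set $\sigma_{-1}=0$. We use the following standard facts about symmetric matrices [CNS, HS, Re].

**(A1)** The matrices with eigenvalues in $\Gamma_j$ form a convex cone, also denoted $\Gamma_j$. For a unit vector $e$, we have $\langle T_je,e\rangle=\sigma_j(A|_{e^\perp})$, and $A\in\Gamma_j$ implies $A|_{e^\perp}\in\Gamma_{j-1}$. Also $\operatorname{tr}T_j=(n-j)\sigma_j$ and $\operatorname{tr}(T_jA)=(j+1)\sigma_{j+1}$. Hence $0<T_j\le n\sigma_jI$ on $\Gamma_k$ for $j<k$.

**(A2)** On $\mathbb R^m$, Newton's inequality reads $\sigma_{j+1}\sigma_{j-1}\le\frac{j(m-j)}{(j+1)(m-j+1)}\sigma_j^2$. Hence $\sigma_1\ge\sigma_2/\sigma_1\ge\dots\ge\sigma_{k+1}/\sigma_k$ on $\Gamma_k$.

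**(A3)** On $\Gamma_k$, the function $F$ is concave, its derivative $(F^{ij})$ is positive definite, and $1/n\le\sum F^{ii}\le n$.

**Lemma 2.1.** *Let $A=\operatorname{diag}(\lambda_1,\dots,\lambda_n)\in\Gamma_k$.*

*(a) If $|e|\le1$ and $\tau_j=\langle T_je,e\rangle$, then*
$$\sigma_{k+1}\le\gamma F\tau_k+(1-\gamma)F(\sigma_k-\tau_k)+\gamma F^2(\sigma_{k-1}-\tau_{k-1}).$$

*(b) For each index $r$, we have $F^{rr}\lambda_r^2\le n\big(F^2+\sum_{i\ne r}F^{ii}\lambda_i^2\big)$.*

*Proof.* (a) The right side equals $F\sigma_k+(2\gamma-1)F\tau_k-\gamma F^2\tau_{k-1}$, which is affine in $(e_1^2,\dots,e_n^2)$. So it suffices to treat $e=0$, which follows from (A2), and the coordinate vectors.

Let $e$ be the $i$-th coordinate vector and $x=\lambda_i$. Then $\tau_j$ is $\sigma_j$ of the other $n-1$ eigenvalues, and $\sigma_j=\tau_j+x\tau_{j-1}$. Put $y=\tau_k/\tau_{k-1}$. By (A2), $\tau_{k+1}\le\gamma y^2\tau_{k-1}$. So the left side minus the right side is at most
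$$\tau_{k-1}\big[\gamma(F-y)^2-x(F-y)\big].$$
The identity $\sigma_k=F\sigma_{k-1}$ gives $F-y=\vartheta x$, where $\vartheta=1-F\tau_{k-2}/\tau_{k-1}\le1$. Moreover $\vartheta=\sigma_{k-1}F^{ii}/\tau_{k-1}>0$. The bracket is therefore $\vartheta(\gamma\vartheta-1)x^2\le0$.

(b) Let $\hat\lambda=(\lambda,-F)\in\mathbb R^{n+1}$, so that $\sigma_k(\hat\lambda)=0$. Write $(\hat\lambda|i)$ for $\hat\lambda$ with the $i$-th entry removed. Then $\sigma_{k-1}(\hat\lambda|i)=\sigma_{k-1}(\lambda)F^{ii}$ for $i\le n$, and
$$\sigma_{k-1}(\lambda)\Big(F^2+\sum_{i\le n} F^{ii}\lambda_i^2\Big)=\sum_{i\le n+1}\sigma_{k-1}(\hat\lambda|i)\hat\lambda_i^2=-(k+1)\sigma_{k+1}(\hat\lambda).$$
We have $\sigma_k(\hat\lambda|r)=-\lambda_r\sigma_{k-1}(\hat\lambda|r)$, and hence $\sigma_{k+1}(\hat\lambda)=\sigma_{k+1}(\hat\lambda|r)-\lambda_r^2\sigma_{k-1}(\hat\lambda|r)$. Newton's inequality for $(\hat\lambda|r)$ now gives
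$$-(k+1)\sigma_{k+1}(\hat\lambda)\ge\Big(1+\frac k{n-k+1}\Big)\lambda_r^2\,\sigma_{k-1}(\hat\lambda|r).$$
The two displays prove (b). ∎

### 2.2. Graphs

For a function $w$ on an open subset of $\mathbb R^n$, put
$$W=\sqrt{1+|Dw|^2},\quad\theta=1/W,\quad\xi=Dw/W,\quad s=|\xi|,\quad A[w]=(\partial_j\xi_i).$$
The matrix $A[w]$ is the shape operator of the graph $z=w(x)$ in the coordinates $x$. We call $w$ *admissible* if the eigenvalues of $A[w]$ lie in $\Gamma_k$.

We write $\nabla$ and $\langle\,,\rangle$ for the connection and metric of the graph, and $h$ for its second fundamental form. Dots and $D$ are Euclidean. In an orthonormal frame on the graph,
$$\begin{gathered}z_{ij}=\theta h_{ij},\qquad\theta_i=-h_{ij}z_j,\qquad\theta_{ij}=-h_{ij;l}z_l-\theta h_{il}h_{lj},\\ (|x|^2/2)_{ij}=\delta_{ij}-z_iz_j-(x\cdot\xi)h_{ij}.\end{gathered}\tag{2.1}$$
Also $\langle\nabla f,\nabla z\rangle=\theta^2Df\cdot Dw$ and $|\nabla z|=s$. From now on,
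$$\tau_j=\langle T_j\nabla z,\nabla z\rangle=\xi\cdot T_j\xi .$$

Where $Dw\ne0$, let $\kappa$ denote the principal curvatures of the level set of $w$. The restriction of $h$ to $(\nabla z)^\perp$ has eigenvalues $s\kappa$. Thus $\tau_j=s^{j+2}\sigma_j(\kappa)$, and $\kappa\in\Gamma_{k-1}$ if $w$ is admissible.

The tensors $T_j$ are divergence-free on the graph. They also satisfy the Euclidean identity $\operatorname{div}(T_jV)=\operatorname{tr}(T_jDV)$ for every vector field $V$ [Re]. In particular, $\operatorname{div}(T_{j-1}\xi)=j\sigma_j(A)$. If $w$ is constant on $\partial U$ with positive outer normal derivative, it follows that
$$j\int_U\sigma_j(A[w])\,dx=\int_{\partial U}s^j\sigma_{j-1}(\kappa).\tag{2.2}$$

Expanding principal minors in a basis containing $Dw/|Dw|$ gives
$$\sigma_j(A[w])=\theta^j\big[\theta^2\sigma_j(D^2w)+(1-\theta^2)\sigma_j(D^2w|_{Dw^\perp})\big].\tag{2.3}$$
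This has two consequences.

- If $D^2w\in\Gamma_{k+1}$, then $w$ is admissible.
- If $w$ is admissible and $\Lambda\ge1$, then $\sigma_{k-1}(A[\Lambda w])\ge0$. Indeed, increasing $\Lambda$ shifts weight in the bracket to the second term, which is positive. Moreover $\sigma_{k-1}(A[\Lambda w])\to\sigma_{k-1}(\kappa)$ on $\{Dw\neq0\}$ as $\Lambda\to\infty$.

**Lemma 2.2.** *Let $w_0,w_1$ be smooth and admissible on the closure of a domain $U$ with outer normal $\mathbf n$. Suppose $w_0=w_1$ and $\partial_{\mathbf n}w_1\ge\partial_{\mathbf n}w_0$ on $\partial U$. Then $\int_U\sigma_k(A[w_1])\ge\int_U\sigma_k(A[w_0])$.*

*Proof.* Let $w_t=(1-t)w_0+tw_1$. All these graphs have the same boundary $\Sigma$. Since $\partial_t\xi=\theta\nabla(w_1-w_0)$,
$$\frac d{dt}\int_U\sigma_k(A[w_t])=\int_{\partial U}\theta\,\mathbf n\cdot T_{k-1}\nabla(w_1-w_0).$$
By (A1), the integrand is a nonnegative multiple of $\sigma_{k-1}(h_t|_{T\Sigma})$. The form $W_th_t|_{T\Sigma}$ is the vector-valued second fundamental form of $\Sigma$ paired with $(-Dw_t,1)$, so it is affine in $t$. It lies in $\Gamma_{k-1}$ for $t=0,1$, and hence for all $t\in[0,1]$. ∎

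Our operator is $G[w]=\theta F(A[w])$. On admissible functions it is elliptic, and it is concave in $D^2w$. Its linearization is
$$Lf=\theta^2F^{ij}f_{ij}+2\theta F^{ij}\theta_if_j-G[w]\langle\nabla z,\nabla f\rangle.\tag{2.4}$$
To see this, note that the Christoffel symbols of the graph are $Wz^ih_{jl}$. So the variation $\dot w=f$ gives $\dot A^i_j=\nabla_j(\theta f^i)-z^ih_{jl}f^l$ and $\dot\theta=-\theta\langle\nabla z,\nabla f\rangle$.

**Comparison principle.** *Let $w_1,w_2$ be admissible in a bounded open set and continuous on its closure. If $w_1\le w_2$ on the boundary and $G[w_1]\ge G[w_2]$ on $\{w_1>w_2\}$, then $w_1\le w_2$.*

Indeed, at a positive maximum of $w_1-w_2$ the gradients agree, so convex combinations of $w_1$ and $w_2$ are admissible nearby. The strong maximum principle then makes the compact set of maximum points open, which is impossible.

## 3. The obstacle problem

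Let $\Omega$ be a domain with $\overline B_a\subset\Omega$ and $\overline\Omega\subset B_1$, where $a>0$. Let $R\ge4$ and $\varepsilon>0$, and put
$$\underline u(x)=\frac1{4n}\log\frac{1+|x|^2}2,\qquad\underline w=\underline u/\varepsilon,\qquad Z=\underline w|_{\partial B_R}.$$
Let $\varphi\ge0$ be smooth, with $\varphi=0$ on $B_a$ and $\varphi\ge Z+1$ outside $\Omega$. Then $\underline w\le\varphi$ on $B_R$. Fix a smooth convex function $\beta$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$.

**Proposition 3.1.** *Let $\varepsilon\le\varepsilon_0(n,R)$. There is a smooth, positive, radially nonincreasing function $p$, equal to $\varepsilon$ on $B_{R/2}$, such that for all small $\delta>0$ the problem*
$$G[w]=p+\beta\big((w-\varphi)/\delta\big)\ \text{ in }B_R,\qquad w=Z\ \text{ on }\partial B_R$$
*has an admissible solution $w_\delta\in C^\infty(\overline B_R)$. With $C$ independent of $\delta$, it satisfies:*

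1. *$\|w_\delta\|_{C^2}\le C$, $\ \underline w\le w_\delta\le\min(Z,\varphi+C\delta)$, and $\partial_rw_\delta>0$ on $\partial B_R$;*
2. *$w_\delta(y)\le w_\delta(x)$ whenever $|y|+2\le|x|\le R$;*
3. *$w_\delta(x)\le C\delta+\frac n\varepsilon\log\frac{|x|}a$ for $a\le|x|\le R/2$.*

*Proof.* Constants in this proof may depend on $n,R,\varepsilon,\varphi$. They never depend on $\delta$ or on the continuity parameter $\mu$ introduced below.

**Step 1: two radial functions.** A radial graph has principal curvatures $y=s/r$, with multiplicity $n-1$, and $s'$.

For $\underline w$ we have $\underline w'=r/(2n\varepsilon(1+r^2))$ and $s'/y=W^{-2}(1-r^2)/(1+r^2)$. The negative part of $s'/y$ tends to $0$ uniformly on $[0,R]$ as $\varepsilon\to0$. Since $F(1,\dots,1,0)=(n-k)/k>1/n$, the function $\underline w$ is admissible for small $\varepsilon$, and
$$G[\underline w]\ge\frac{\underline w'}{nr(1+\underline w'^2)}\ge\varepsilon .$$
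The last inequality holds because both $\varepsilon\underline w'^2$ and $\varepsilon$ are at most $\underline w'/(2nr)$. We also require $\varepsilon R\le1$.

Let $\eta\in(0,\frac12)$, to be fixed in Step 3. Choose smooth monotone cutoffs $\chi_0,\chi_1$ as follows:

- $\chi_0=0$ on $[0,R/4]$ and $\chi_0=1$ on $[R/2,R]$;
- $\chi_1=1$ on $[0,R/2]$ and $\chi_1=0$ on $[3R/4,R]$.

Define $y(r)$ by
$$y(0)=\varepsilon/n,\qquad ry'/y=-\tfrac nk(1-\eta^{\chi_0}).$$
Then $y_*:=4^{-n}\varepsilon/n\le y\le\varepsilon/n$. Let $\overline w$ be the increasing radial function with $s=ry$ and $\overline w(R)=Z$. We have $\sigma_j(A[\overline w])=\binom njy^j\big(1-\frac jk(1-\eta^{\chi_0})\big)$. So $\overline w$ is admissible, and
$$p_0:=G[\overline w]=(n-k+1)\,y\sqrt{1-r^2y^2}\,\frac{\eta^{\chi_0}}{1+(k-1)\eta^{\chi_0}}\le\varepsilon\eta^{\chi_0}.$$
On $[R/2,R]$, put $m=\frac nk(1-\eta)$. Then $r(\log p_0)'=-m+(m-1)s^2/(1-s^2)<0$ there, since $s\le1/3$.

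For $\mu\in[0,1]$ set $p_\mu=p_0(\varepsilon/p_0)^{\mu\chi_1}$. Then
$$p_0\le p_\mu\le\varepsilon,\qquad p_\mu\le\eta\ \text{ for }r\ge3R/4,\qquad|D\log p_\mu|\le C\log(1/\eta),$$
with $C$ independent of $\eta$. The function $p=p_1$ is nonincreasing and equals $\varepsilon$ on $B_{R/2}$.

We consider admissible solutions of
$$G[w]=\psi:=p_\mu+\beta(\zeta/\delta),\qquad\zeta=w-\varphi-(1-\mu)Z,\qquad w|_{\partial B_R}=Z.\tag{3.1}$$
For $\mu=0$, the function $\overline w$ is a solution.

**Step 2: height.** On $\{w<\underline w\}$ the penalty term vanishes. Comparison therefore gives $\underline w\le w\le\overline w\le Z$. Hence $\zeta<0$ outside $\Omega$, and $\overline w'(R)\le\partial_rw\le\underline w'(R)$ on $\partial B_R$.

At a positive maximum of $\zeta$ we have $Dw=D\varphi$ and $D^2w\le D^2\varphi$. There
$$\beta(\zeta/\delta)\le G[w]\le\sigma_1(A[w])\le\sigma_1(A[\varphi])\le C.$$
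Thus $\zeta\le C\delta$ everywhere.

**Step 3: gradient.** Suppose $\log\theta+z$ attains its minimum at an interior point where $|Dw|\ge\sup|D\varphi|$. At that point $\nabla\theta=-\theta\nabla z$, so $F=\psi/\theta$ has gradient $\nabla F=W\nabla\psi+F\nabla z$. By (2.1),
$$0\le F^{ij}(\log\theta+z)_{ij}\le-W\langle\nabla F,\nabla z\rangle+\psi=-D\psi\cdot Dw-\psi|Dw|^2+\psi.$$
Since $D\zeta\cdot Dw\ge0$ and $\psi\ge p_\mu$, we get $|Dw|\le1+|D\log p_\mu|$ at that point. Together with Step 2, this gives
$$W\le C\log(1/\eta)\quad\text{on }\overline B_R,$$
with $C$ independent of $\eta$. We can therefore fix $\eta$ so small that every solution satisfies
$$\psi\le\frac{\theta^4}{4nR}\quad\text{and}\quad F\le\frac{y_*}{2n}\qquad\text{on }\mathcal A=\{3R/4\le|x|\le R\}.\tag{3.2}$$
From now on constants may depend on $\eta$.

**Step 4: second derivatives on $\partial B_R$.** The tangential part of $h$ is $(s/R)I$, and $y_*\le s/R\le1$.

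For the mixed derivatives we use a device of Ivochkina [Iv]. Let $Y$ range over the rotation fields $x_i\partial_j-x_j\partial_i$. By rotation invariance, $L(Yw)=0$ in $\mathcal A$. Put $\Theta=\sum_Y(Yw)^2$. In a principal frame $e_i$, with curvatures $\lambda_i$,
$$L\Theta=2\theta^2\sum_{Y,i}F^{ii}(Yw)_i^2,\qquad(Yw)_i=W\lambda_i\langle Y,e_i\rangle+O(1).$$
Here $Y$ is regarded as tangent to the graph through the coordinates $x$.

The fields $Y$ span a hyperplane of the tangent space, uniformly on $\mathcal A$. All but at most one of the $e_i$ have a projection onto it of squared length at least $1/2$. So Lemma 2.1(b), (A3) and (3.2) give
$$L\Theta\ge cS-C,\qquad S=\sum F^{ii}\lambda_i^2,$$
for some $c>0$.

Let $V=\Theta\pm Yw$, and let $L_0$ be $L$ without the middle term in (2.4). Since $|\theta_i|\le|\lambda_i|$,
$$|2\theta F^{ii}\theta_iV_i|\le cS+c^{-1}\theta^2F^{ii}V_i^2 .$$
It follows that $L_0e^{V/c}\ge-C$. For $b=(R^2-|x|^2)/2$, formulas (2.1) and (3.2) give
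$$L_0b\le-\theta^4/n+2R\psi\le-\theta^4/(2n).$$
The function $V$ is bounded and vanishes on $\partial B_R$. The maximum principle yields $e^{V/c}-1\le Cb$ in $\mathcal A$. Hence $|Yw|\le Cb$, which bounds the mixed derivatives on $\partial B_R$.

Finally, the equation $\sigma_k-F\sigma_{k-1}=0$ is affine in the double normal entry of $h$. Its coefficient is $\sigma_{k-1}-F\sigma_{k-2}$, with the $\sigma_j$ evaluated at $(s/R,\dots,s/R)\in\mathbb R^{n-1}$. By (3.2) this is at least $\frac12y_*^{k-1}$. All other terms are bounded, so $|D^2w|\le C$ on $\partial B_R$.

**Step 5: second derivatives inside.** We claim that there are $c_*,C_*>0$ such that
$$|D\zeta|\le c_*\ \text{ on }\{\zeta\ge0\}\quad\Longrightarrow\quad|D^2w|\le C_*\ \text{ on }\overline B_R.\tag{3.3}$$

Let $\lambda_1$ be the largest principal curvature. Since $\sigma_1>0$, it suffices to bound $\Lambda=\max\lambda_1/\theta$. By Step 4 we may assume the maximum is interior. Take a principal frame there and extend it by radial parallel transport. Then $h_{11}-\Lambda\theta$ has a local maximum, so $\nabla h_{11}=\Lambda\nabla\theta$.

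Simons' identity and the concavity of $F$ give
$$F^{ii}h_{11;ii}\ge F_{;11}+F\lambda_1^2-\lambda_1S.$$
By (2.1), $F^{ii}\theta_{ii}=-\langle\nabla F,\nabla z\rangle-\theta S$. The terms containing $S$ cancel in $F^{ii}(h_{11}-\Lambda\theta)_{ii}\le0$. Multiplying by $\theta$, we obtain
$$0\ge\theta F_{;11}+\psi\lambda_1^2+\lambda_1\langle\nabla F,\nabla z\rangle.$$
Now differentiate $\psi=\theta F$ twice, and use
$$\theta_{11}=-\Lambda\langle\nabla\theta,\nabla z\rangle-\theta\lambda_1^2,\qquad-2\theta_1F_{;1}\ge-2\theta_1\psi_1/\theta=2\Lambda z_1\psi_1 .$$
The result is
$$0\ge2\psi\lambda_1^2+\psi_{11}+\Lambda\big(\langle\nabla\psi,\nabla z\rangle+2z_1\psi_1\big).\tag{3.4}$$

The contribution of $p_\mu$ to the last two terms is at least $-C(1+\lambda_1)$. Since $\beta''\ge0$ and $|\nabla\zeta|\le|D\zeta|$, the contribution of the penalty is at least
$$\delta^{-1}\beta'(\zeta/\delta)\big[\zeta_{11}-3\Lambda|D\zeta|\big].$$
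Here $\zeta_{11}\ge\lambda_1\theta(1+D\varphi\cdot Dw)-C$.

Choose $c_*$ small in terms of the gradient bound. Then $|D\zeta|\le c_*$ implies $1+D\varphi\cdot Dw\ge\frac12$ and $3|D\zeta|\le\theta^2/4$. So wherever $\beta'\neq0$, the bracket is at least $\lambda_1\theta/4-C$. Either $\lambda_1\le C$, or the penalty contributes a nonnegative amount. In the second case (3.4) and $\psi\ge\min p_0>0$ again give $\lambda_1\le C$. This proves (3.3). We enlarge $C_*$ so that $|D^2\overline w|\le C_*$.

**Step 6: continuity method.** Suppose a solution satisfies $|D^2w|\le C_*+1$. Recall that $\zeta\le C\delta$ and $\{\zeta\ge0\}\subset B_1$. Taylor's formula with a step of length $\sqrt\delta$ gives $|D\zeta|\le C'\sqrt\delta$ on $\{\zeta\ge0\}$. For small $\delta$, (3.3) then improves the bound to $|D^2w|\le C_*$.

Fix such a $\delta$. Consider the set of $\mu$ for which (3.1) has a smooth admissible solution with $|D^2w|\le C_*$. It contains $0$. It is open, because $L-\delta^{-1}\beta'$ is invertible with zero boundary data and because of the improvement just proved.

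The set is also closed. Indeed, (A2) gives $\sigma_j\ge(\min p_0)^j$ for $j\le k$, so the curvatures stay in a compact subset of $\Gamma_k$. The equation is thus uniformly elliptic and concave, and the global Evans–Krylov and Schauder estimates apply [GT, Ch. 17]. So there is a solution for $\mu=1$, and it satisfies (1).

**Step 7: properties (2) and (3).** We use Aleksandrov reflection, as in [CG]. Let $|e|=1$ and $m\ge1$, and let $x^*$ be the reflection of $x$ in the plane $\{x\cdot e=m\}$. On the cap $\{x\in B_R:x\cdot e>m\}$, the function $w^*(x)=w(x^*)$ satisfies
$$G[w^*](x)\ge p(x^*)\ge p(x)=G[w](x).$$
Also $w^*\le w$ on the boundary of the cap, so $w^*\le w$ in the cap. If $|x|\ge|y|+2$, the bisector of $x$ and $y$ has distance $(|x|^2-|y|^2)/(2|x-y|)\ge1$ from the origin. This proves (2).

Let $\tilde w$ be the right side of (3). Then $w\le\tilde w$ for $|x|=a$ and for $|x|=R/2$. At an interior maximum of $w-\tilde w$ we would have
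$$n/r=\varepsilon|Dw|\le F\le\sigma_1(A[w])\le\sigma_1(A[\tilde w])\le(n-1)/r,$$
which is impossible. This proves (3). ∎

## 4. The main estimate

**Proposition 4.1.** *Let $K$ be a compact subset of a domain $\Omega$. Then*
$$I_k^+(\Omega)\ge\mathcal I^{\frac{n-1-k}{n-k}}$$
*in each of the following cases:*

*(a) $\mathcal I=Q_{k-1}(K)$;*

*(b) $\mathcal I=I_{k-1}(E)$, where $K=\overline E$ and $E$ is a domain with an entire $(k+1)$-convex defining function.*

The proof occupies this section. After translating and scaling, $\overline B_a\subset\Omega$ and $\overline\Omega\subset B_1$. We first let $\delta\to0$, then $\varepsilon\to0$, and finally $R\to\infty$.

### 4.1. The obstacle and the limit $\delta\to0$

Let $d$ be the signed distance to $\partial\Omega$, negative inside. Take $\varphi=P(d)$, where $P$ is smooth and nondecreasing and satisfies:

- $P=0$ on $(-\infty,-\varepsilon]$, $P(0)\ge Z+1$, and $P$ is constant on $[\varepsilon,\infty)$;
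- on $(-\varepsilon,0]$ we have $P'>0$ and $P''\ge0$, with $P''=0$ wherever $P\ge1$.

For small $\varepsilon$, the function $\varphi$ is smooth and vanishes on $K\cup\overline B_a$.

Along a sequence $\delta\to0$, the solutions $w_\delta$ converge in $C^1$ and weakly-$*$ in $W^{2,\infty}$ to a function $w\in C^{1,1}(\overline B_R)$ with $w\le\varphi$. Minors of Jacobian matrices are weakly continuous, so $\sigma_j(A[w_\delta])\to\sigma_j(A[w])$ weakly-$*$ in $L^\infty$. Write
$$\sigma_j=\sigma_j(A[w]),\qquad u=\varepsilon w,\qquad q=\varepsilon W .$$
By (A2) and the equation, almost everywhere in $B_{R/2}$,
$$\sigma_j\ge q\sigma_{j-1}>0\quad(1\le j\le k),\qquad F=q\ \text{ on }\{w<\varphi\}.\tag{4.1}$$
By (2.2) applied to $w_\delta$ on $B_R$,
$$\int_{B_{R/2}}\sigma_j\,dx\le C(n,R)\qquad(0\le j\le k).\tag{4.2}$$

Let $t_*$ be the value of $\underline u$ on $\partial B_{R/2}$. Since $u\ge\underline u>-1$, we have $\{u<t_*\}\subset B_{R/2}$. A *test function* is a smooth function $f$ on $\mathbb R$, independent of $\varepsilon$, that vanishes on $[t',\infty)$ for some $t'<t_*$.

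From now on constants are independent of $\varepsilon$ and $\delta$. The symbols $O(\varepsilon)$ and $o(1)$ refer to $\varepsilon\to0$ with $R$ and the test functions fixed. The integral identities below involve at most two derivatives of $w$, so they extend from smooth functions to $C^{1,1}$ functions by mollification.

For $0\le j\le k$ define
$$\Phi_j(t)=(j+1)\int_{\{u<t\}}\sigma_{j+1}\,dx,\qquad J_j(f)=\int_{\mathbb R}f\,\Phi_j\,dt .$$
By (2.2), $\Phi_j(t)$ is a regularized form of $\int_{\{u=t\}}\sigma_j(\kappa)$. We have
$$J_j(-f')=(j+1)\int f(u)\sigma_{j+1}\,dx,\qquad J_j(f)=\int f(u)\,q\tau_j\,dx.\tag{4.3}$$
The first identity is Fubini's theorem. For the second, apply the first to $t\mapsto\int_t^\infty f$ and integrate by parts, using $(j+1)\sigma_{j+1}=\operatorname{div}(T_j\xi)$.

### 4.2. Error terms

**Lemma 4.2.** *For every test function $f$,*
$$\int f(u)\,q(\sigma_j-\tau_j)\,dx=O(\varepsilon)\quad(0\le j\le k),\qquad\int f(u)\,q^2(\sigma_{k-1}-\tau_{k-1})\,dx=O(\varepsilon).$$

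*Proof.* Since $\sigma_0-\tau_0=1-s^2=W^{-2}$, the first claim is clear for $j=0$, and the second is clear for $k=1$.

Let $j\ge1$. From $W^{-2}=1-|\xi|^2$ we get
$$DW\cdot T_{j-1}\xi=W^3\,\xi\cdot AT_{j-1}\xi=W^3(s^2\sigma_j-\tau_j).$$
For a smooth function $\Xi=\Xi(W)$, integrating the divergence of $f(u)\,\Xi\,T_{j-1}\xi$ gives
$$\int f(u)W^3\Xi'\,(s^2\sigma_j-\tau_j)=-j\int f(u)\,\Xi\,\sigma_j-\int f'(u)\,\Xi\,q\tau_{j-1}.$$
For $j\le k$, (A1) and (4.1) give $0\le q\tau_{j-1}\le n\sigma_j$. So the right side is bounded in absolute value by $C\int_{B_{R/2}}|\Xi|\sigma_j$.

For the first claim take $\Xi=-\varepsilon/W$, so that $W^3\Xi'=q$ and $|\Xi|\le\varepsilon$. For the second take $j=k-1$ and $\Xi=\varepsilon^2\log W$. Then $W^3\Xi'=q^2$ and $0\le\Xi\sigma_{k-1}\le\varepsilon q\sigma_{k-1}\le\varepsilon\sigma_k$.

In both cases the right side is $O(\varepsilon)$ by (4.2). Replacing $s^2$ by $1$ on the left also costs $O(\varepsilon)$. ∎

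In particular,
$$J_j(f)=\int f(u)\,q\sigma_j\,dx+O(\varepsilon)\qquad(0\le j\le k).\tag{4.4}$$
Thus $J_j(f)\ge-O(\varepsilon)$ whenever $f\ge0$.

### 4.3. Growth inequalities

**Lemma 4.3.** *Let $f\ge0$ be a test function.*

*(a) $J_{k-1}(-f'-kf)\ge-O(\varepsilon)$.*

*(b) If $f\le1$ on $[0,\infty)$, then $J_k(-f'-\alpha f)\le\omega_kI_k^+(\Omega)+o(1)$.*

*(c) If $f(u)$ vanishes outside $B_r$, then $J_{j-1}(f)/\omega_{j-1}\le rJ_j(f)/\omega_j+O(\varepsilon)$ for $1\le j\le k$.*

*Proof.* (a) By (4.3), (4.1) and (4.4),
$$J_{k-1}(-f')=k\int f(u)\sigma_k\ge k\int f(u)q\sigma_{k-1}=kJ_{k-1}(f)+O(\varepsilon).$$

(b) Put
$$\mathcal R=\gamma q\tau_k+(1-\gamma)q(\sigma_k-\tau_k)+\gamma q^2(\sigma_{k-1}-\tau_{k-1}).$$
By Lemma 4.2 and (4.3),
$$J_k(-f'-\alpha f)=(k+1)\int f(u)(\sigma_{k+1}-\mathcal R)+O(\varepsilon).$$
Off the contact set $\mathcal C=\{w=\varphi\}$, we have $\sigma_{k+1}\le\mathcal R$ almost everywhere in $B_{R/2}$, by (4.1) and Lemma 2.1(a). On $\mathcal C$ we have $u\ge0$, and so $f(u)\le1$. It remains to estimate $\int_{\mathcal C}(\sigma_{k+1})_+$ and $\int_{\mathcal C}\mathcal R_-$, where the subscripts denote positive and negative parts.

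Almost everywhere on $\mathcal C$, the first and second derivatives of $w$ and $\varphi$ agree, and $A[w]\in\Gamma_k$. Since $w\le Z$, it follows that up to a null set $\mathcal C$ lies in the collar $\{-\varepsilon<d<0\}$.

On $\mathcal C$ the eigenvalues of $A$ are $(s\kappa,s')$. Here $\kappa$ is the curvature vector of the level set of $d$, and $s=P'/\sqrt{1+P'^2}$ is a function of $d$ with $s'\ge0$. The vector $\kappa$ is bounded and lies in $\Gamma_{k-1}$, so $\sigma_k(\kappa)\le\sigma_k^+(\kappa)$. Therefore
$$(k+1)\sigma_{k+1}=(k+1)s^{k+1}\sigma_{k+1}(\kappa)+(s^{k+1})'\sigma_k(\kappa)\le C+(s^{k+1})'\sigma_k^+(\kappa).$$
Integrate the right side over the whole collar in normal coordinates. Since $\int_{-\varepsilon}^0(s^{k+1})'\le1$ and $\sigma_k^+$ is continuous,
$$(k+1)\int_{\mathcal C}(\sigma_{k+1})_+\le\int_{\partial\Omega}\sigma_k^+(\kappa)+o(1).$$

On $\mathcal C$ we also have
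$$\tau_j=s^{j+2}\sigma_j(\kappa),\qquad\sigma_j-\tau_j=(1-s^2)s^j\sigma_j(\kappa)+s's^{j-1}\sigma_{j-1}(\kappa).$$
Hence $\mathcal R_-\le q\,(\sigma_k(\kappa))_-$. Where $P\ge1$ we have $s'=0$, so $A\in\Gamma_k$ forces $\sigma_k(\kappa)>0$. Consequently
$$\int_{\mathcal C}\mathcal R_-\le C\varepsilon\int_{(-\varepsilon,0)\cap\{P<1\}}(1+P')\le C\varepsilon .$$
This proves (b).

(c) By (2.1), the divergence on the graph of $T_{j-1}\nabla(|x|^2/2)$ is
$$(n-j+1)\sigma_{j-1}-\tau_{j-1}-j(x\cdot\xi)\sigma_j.$$
Multiply by $\varepsilon f(u)$ and integrate against the area element $W\,dx$. After integration by parts, the result is bounded in absolute value by $C\varepsilon\int_{B_{R/2}}q\sigma_{j-1}=O(\varepsilon)$.

On the support of $f(u)$ we have $x\cdot\xi\le r$ and $\sigma_j\ge0$. So (4.3) and (4.4) give $(n-j)J_{j-1}(f)\le jrJ_j(f)+O(\varepsilon)$. Finally, $(n-j)\omega_{j-1}=j\omega_j$. ∎

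### 4.4. The initial lower bound

**Lemma 4.4.** *Let $f\in C_c^\infty(0,t_*)$ satisfy $f\ge0$ and $\int f=1$. Then $J_{k-1}(f)\ge\omega_{k-1}\mathcal I-o(1)$.*

*Proof.* Define $\Phi^\delta_{k-1}$ using the smooth function $w_\delta$ in place of $w$. By the first identity in (4.3) and weak continuity, $\int f\Phi_{k-1}^\delta\to J_{k-1}(f)$ as $\delta\to0$. For small $\delta$ and almost every $t\in\operatorname{supp}f$, the set $U_t=\{\varepsilon w_\delta<t\}$ is a strictly $(k-1)$-convex domain containing $K$.

*Case (a).* By (2.2) and the definition of $Q_{k-1}$,
$$\omega_{k-1}Q_{k-1}(K)-\Phi_{k-1}^\delta(t)\le\int_{\partial U_t}(1-s^k)\sigma_{k-1}(\kappa).$$
We have $|Dw_\delta|(1-s^k)\le k|Dw_\delta|W^{-2}\le k$. The coarea formula therefore gives
$$\omega_{k-1}Q_{k-1}(K)-\int f\Phi^\delta_{k-1}\le k\varepsilon\sup f\int_{\{Dw_\delta\ne0\}}\sigma_{k-1}(\kappa)\,dx .$$
The last integral is at most $C(n,R)$. This is clear for $k=1$. For $k\ge2$, use the second consequence of (2.3). By Fatou's lemma the integral is at most $\liminf_{\Lambda\to\infty}\int_{B_R}\sigma_{k-1}(A[\Lambda w_\delta])$, which is bounded by (2.2).

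*Case (b).* Let $v$ be the defining function of $E$, and let $\ell>0$. For the function $\Lambda v$, the flux of $T_{k-1}\xi$ through $\partial E$ is $\int_{\partial E}s^k\sigma_{k-1}(\kappa)$. It tends to $\omega_{k-1}I_{k-1}(E)$ as $\Lambda\to\infty$.

Fix a large $\Lambda$, mollify $\Lambda v$, and add a small positive multiple of $|x|^2$. This gives a smooth function $v_1$, independent of $\varepsilon$, with $D^2v_1\in\Gamma_{k+1}$ and
$$k\int_E\sigma_k(A[v_1])\ge\omega_{k-1}I_{k-1}(E)-\ell .$$
By (2.3), $v_1$ is admissible.

Let $t_0=\min\operatorname{supp}f>0$. For small $\varepsilon$ we can add a constant to $v_1$ so that $1<v_1<t_0/\varepsilon$ on $\overline B_R$. By Sard's theorem we can also arrange that $0$ is a regular value of $w_\delta-v_1$. For small $\delta$, the domain $U=\{w_\delta<v_1\}$ then satisfies $E\subset U\subset U_t$ for all $t\in\operatorname{supp}f$. By Lemma 2.2,
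$$\Phi^\delta_{k-1}(t)\ge k\int_U\sigma_k(A[w_\delta])\ge k\int_U\sigma_k(A[v_1])\ge\omega_{k-1}I_{k-1}(E)-\ell .$$
Since $\ell$ is arbitrary, the lemma follows. ∎

### 4.5. Proof of Proposition 4.1

For $0<t<t_*$ let $r^\varepsilon(t)=\max\{|x|:u(x)\le t\}$. This function is nondecreasing. By Proposition 3.1,
$$ae^{t/n}\le r^\varepsilon(t)\le R/2,\qquad u\le t\ \text{ on }\{|x|\le r^\varepsilon(t)-2\}.$$
By Helly's theorem, $r^\varepsilon$ converges pointwise along a sequence $\varepsilon\to0$. Choose a continuity point $t_1\in(t_*/2,t_*)$ of the limit, and let $\bar r$ be the value there. Then $\bar r\ge ae^{t_*/(2n)}$, which tends to infinity with $R$. We assume $\bar r>3$.

For each small $\ell>0$, and all sufficiently small $\varepsilon$ in the sequence,
$$B_{\bar r-3}\subset\{u<t\}\subset B_{\bar r+1}\qquad\text{for }|t-t_1|<\ell .\tag{4.5}$$

Choose nonnegative functions $f_0\in C_c^\infty(0,\ell)$ and $f_1\in C_c^\infty(t_1-\ell,t_1+\ell)$, each with integral one. Apply Lemma 4.3(b) to $e^{-\alpha t}\int_t^\infty f_1$, and Lemma 4.3(a) to $e^{-kt}\int_{-\infty}^t(f_0-f_1)$. This gives
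$$J_k(e^{-\alpha t}f_1)\le\omega_kI_k^+(\Omega)+o(1),\qquad J_{k-1}(e^{-kt}f_1)\ge J_{k-1}(e^{-kt}f_0)-o(1).$$

The numbers $J_j(f_1)/\omega_j$ are bounded. For $j<k$ this follows from (4.2), and for $j=k$ from the first inequality and (4.4). Pass to a subsequence along which they converge, and call the limits $m_j$. By (4.4) and Lemma 4.4,
$$m_k\le e^{\alpha(t_1+\ell)}I_k^+(\Omega),\qquad m_{k-1}\ge e^{k(t_1-2\ell)}\,\mathcal I.\tag{4.6}$$

Since $q\ge|Du|$, formula (4.4), the coarea formula, the isoperimetric inequality and (4.5) give $m_0\ge(\bar r-3)^{n-1}$. Lemma 4.3(c) gives $m_{j-1}\le(\bar r+1)m_j$ for $1\le j\le k$. Thus $m_{k-1}\ge(\bar r-3)^{n-1}(\bar r+1)^{1-k}$, and
$$m_k\ge\frac{m_{k-1}}{\bar r+1}\ge\Big(\frac{\bar r-3}{\bar r+1}\Big)^{\frac{n-1}{n-k}}m_{k-1}^{\frac{n-1-k}{n-k}}.$$
Insert (4.6). Because $\alpha=k\frac{n-1-k}{n-k}$, the factors containing $t_1$ cancel:
$$I_k^+(\Omega)\ge e^{-3\alpha\ell}\Big(\frac{\bar r-3}{\bar r+1}\Big)^{\frac{n-1}{n-k}}\mathcal I^{\frac{n-1-k}{n-k}}.$$
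Let $\ell\to0$ and then $R\to\infty$. ∎

## 5. Proofs of Theorems 1–3

**Proof of Theorem 2.** The first inequality is the isoperimetric inequality. Taking the infimum over $\Omega$ in Proposition 4.1(a) gives $\rho_{k-1}(K)\le\rho_k(K)$ for $1\le k\le n-2$. ∎

Using outer parallel domains and the continuity of $\sigma_k^+$, we see that
$$Q_k(\overline\Omega)\le I_k^+(\Omega).\tag{5.1}$$
If $\Omega$ is $k$-convex, then $I_k^+(\Omega)=I_k(\Omega)$.

**Proof of Theorem 3.** In the first case, Proposition 4.1(b), with $l+1$ in place of $k$, gives $r_l(\Omega)\le\rho_{l+1}(\overline\Omega)$. In the second case, $r_0(\Omega)\le\rho_0(\overline\Omega)$ by definition. Theorem 2 and (5.1) finish the proof. ∎

**Proof of Theorem 1.** The inequality follows from Theorem 2 and (5.1), and balls give equality.

Suppose equality holds for $\Omega$, and put $r=r_{-1}(\Omega)$. Then $\Omega$ minimizes $I_k^+-r_{-1}^{\,n-1-k}$ among all domains. Let $\Sigma\subset\partial\Omega$ be the relatively open set where $\kappa\in\Gamma_k$. Under a normal variation with speed $f\in C_c^\infty(\Sigma)$, the first variation of $\int\sigma_k^+$ is $(k+1)\int f\sigma_{k+1}$ [Re]. It follows that
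$$\sigma_{k+1}(\kappa)=\binom{n-1}{k+1}r^{-k-1}\quad\text{on }\Sigma .$$
By Maclaurin's inequalities, $\sigma_1,\dots,\sigma_k$ have positive lower bounds on $\Sigma$. So $\Sigma$ is also closed, and it is a union of components of $\partial\Omega$.

Ros [Ro] proved that a closed connected embedded hypersurface with constant $\sigma_{k+1}$ is a round sphere. So each component of $\Sigma$ is a sphere of radius $r$. Since $I_k^+(\Omega)=r^{n-1-k}$, there is exactly one.

The outer boundary of each component of $\Omega$ contains a strictly convex point, and so it is this sphere. Hence $\Omega$ lies in a ball of the same volume, and therefore equals that ball. ∎

## 6. The Faber–Krahn inequality

The following is the subsolution of Xiao [X] and Li–Xiao [LX].

**Lemma 6.1.** *Let $\Omega$ be star-shaped about $0$ and strictly $(j-1)$-convex. Let $\mathfrak b$ be the $1$-homogeneous function equal to $1$ on $\partial\Omega$. For large $N$, the function $\mathfrak b^N-1$ is an entire $j$-convex defining function of $\Omega$.*

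*Proof.* On $\partial\Omega$, for $1\le i\le j$,
$$N^{-i}\sigma_i(D^2\mathfrak b^N)=\sigma_i(D^2\mathfrak b)+(N-1)|D\mathfrak b|^{i+1}\sigma_{i-1}(\kappa).$$
This is positive for large $N$. By homogeneity, $D^2\mathfrak b^N\in\Gamma_j$ away from $0$. Finally, $\mathfrak b^N\in C^2(\mathbb R^n)$ for $N>2$. ∎

**Proof of Theorem 4.** Now $2\le k\le n-1$. Let $u$ be the eigenfunction and $\Omega_t=\{u<t\}$. The regular values of $u$ form an open set $\mathcal T$ of full measure in $(\min u,0)$. For $t\in\mathcal T$ the domain $\Omega_t$ is strictly $(k-1)$-convex, but we do not know that it is star-shaped.

*Gluing.* Take $N$ from Lemma 6.1 with $j=k$. Since $u$ is Lipschitz, $v_0=C(\mathfrak b^N-1)$ satisfies $v_0\le2u$ in $\Omega$ for large $C$. For $t\in\mathcal T$ put
$$v=\max(u+t/2,\,v_0)\ \text{ in }\Omega,\qquad v=v_0\ \text{ outside }\Omega.$$
Then $v=v_0$ near $\partial\Omega$, and $v=u+t/2$ on $\{u<t/2\}$. So $v-3t/2$ is an entire $k$-convex defining function of $\Omega_t$.

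Set $\varrho(t)=r_{k-2}(\Omega_t)$. Theorems 3 and 1 give
$$I_{k-1}(\Omega_t)\ge\varrho(t)^{n-k},\qquad|\Omega_t|\le|B_{\varrho(t)}|.\tag{6.1}$$
For $k=2$ the second inequality is the classical isoperimetric inequality.

By (2.3), $\sigma_{k-1}(A[\Lambda u])\ge0$ for all $\Lambda>0$. Applying (2.2) and letting $\Lambda\to\infty$ shows that $\varrho$ is nondecreasing on $\mathcal T$. The same argument on $\Omega\setminus\Omega_t$, applied to mollifications of $\Lambda v$, shows that $\varrho(t)\le\varrho_0:=r_{k-2}(\Omega)$.

*Symmetrization.* We follow Tso [Ts]. On $\mathcal T$, the first variation formula and the divergence theorem give
$$\varrho^{n-k}\varrho'=\frac1{\omega_{k-1}}\int_{\partial\Omega_t}\frac{\sigma_{k-1}(\kappa)}{|Du|}>0,\qquad k\int_{\Omega_t}\sigma_k(D^2u)=\int_{\partial\Omega_t}|Du|^k\sigma_{k-1}(\kappa).$$
By Hölder's inequality and (6.1),
$$\int_{\Omega_t}\sigma_k(D^2u)\ge\binom nk|B_1|\,\varrho^{n-k}(\varrho')^{-k}.\tag{6.2}$$

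For $0\le r\le\varrho_0$ define $U(r)=-|\{t\in\mathcal T:\varrho(t)>r\}|$. Changing variables on each interval of $\mathcal T$ shows that $U$ is absolutely continuous. Its derivative is $1/\varrho'(t)$ at $r=\varrho(t)$, and vanishes almost everywhere off $\varrho(\mathcal T)$. Also $U(\varrho_0)=0$, and $U<t$ on $[0,\varrho(t))$. Integrating (6.2) in $t$, and using the volume bound in (6.1), we obtain
$$\begin{gathered}\lambda_k(\Omega)\int_\Omega|u|^{k+1}\ge\binom nk|B_1|\int_0^{\varrho_0}r^{n-k}(U')^{k+1}dr,\\ \int_\Omega|u|^{k+1}\le n|B_1|\int_0^{\varrho_0}r^{n-1}|U|^{k+1}dr.\end{gathered}\tag{6.3}$$

Let $\varrho_1>\varrho_0$, and let $\phi<0$ be the eigenfunction of $B_{\varrho_1}$. It is radial by uniqueness, it has $\phi'\ge0$, and it satisfies
$$\binom nk\big(r^{n-k}(\phi')^k\big)'=n\lambda_k(B_{\varrho_1})\,r^{n-1}|\phi|^k .$$
Multiply by $|U|^{k+1}/|\phi|^k$ and integrate by parts on $[0,\varrho_0]$. With $X=|U|\phi'/|\phi|$, Young's inequality gives
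$$\begin{aligned}n\lambda_k(B_{\varrho_1})\int_0^{\varrho_0}r^{n-1}|U|^{k+1}&=\binom nk\int_0^{\varrho_0}r^{n-k}\big[(k+1)X^kU'-kX^{k+1}\big]\\&\le\binom nk\int_0^{\varrho_0}r^{n-k}(U')^{k+1}.\end{aligned}$$
With (6.3), this yields $\lambda_k(\Omega)\ge\lambda_k(B_{\varrho_1})=\varrho_1^{-2k}\lambda_k(B_1)$. Let $\varrho_1\to\varrho_0$. ∎

## References

- [AFM] V. Agostiniani, M. Fogagnolo, L. Mazzieri, *Minkowski inequalities via nonlinear potential theory*, Arch. Ration. Mech. Anal. 244 (2022).
- [CNS] L. Caffarelli, L. Nirenberg, J. Spruck, *The Dirichlet problem for nonlinear second order elliptic equations III*, Acta Math. 155 (1985).
- [CW1] S.-Y. A. Chang, Y. Wang, *Inequalities for quermassintegrals on k-convex domains*, Adv. Math. 248 (2013).
- [CW2] S.-Y. A. Chang, Y. Wang, *Some higher order isoperimetric inequalities via the method of optimal transport*, Int. Math. Res. Not. (2014).
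- [CG] B. Chow, R. Gulliver, *Aleksandrov reflection and geometric evolution of hypersurfaces*, Comm. Anal. Geom. 9 (2001).
- [FM] M. Fogagnolo, L. Mazzieri, *A sharp total mean curvature inequality in $\mathbb R^3$*, arXiv:2612.06586.
- [FS] A. Freire, F. Schwartz, *Mass-capacity inequalities for conformally flat manifolds with boundary*, Comm. Partial Differential Equations 39 (2014).
- [Ga] N. Gavitone, *Isoperimetric estimates for eigenfunctions of Hessian operators*, Ric. Mat. 58 (2009).
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
- [GL] P. Guan, J. Li, *The quermassintegral inequalities for k-convex starshaped domains*, Adv. Math. 221 (2009).
- [HI] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).
- [HS] G. Huisken, C. Sinestrari, *Convexity estimates for mean curvature flow and singularities of mean convex surfaces*, Acta Math. 183 (1999).
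- [Iv] N. Ivochkina, *The Dirichlet problem for the equations of curvature of order m*, Leningrad Math. J. 2 (1991).
- [LX] Y. Y. Li, L. Xiao, *Exterior Dirichlet problem for Hessian equations on a non-convex ring*, arXiv preprint (2025).
- [Q] G. Qiu, *A family of higher-order isoperimetric inequalities*, Commun. Contemp. Math. 17 (2015).
- [Re] R. Reilly, *On the Hessian of a function and the curvatures of its graph*, Michigan Math. J. 20 (1973); *Variational properties of functions of the mean curvatures for hypersurfaces in space forms*, J. Differential Geom. 8 (1973).
- [Ro] A. Ros, *Compact hypersurfaces with constant higher order mean curvatures*, Rev. Mat. Iberoamericana 3 (1987).
- [T1] N. Trudinger, *Isoperimetric inequalities for quermassintegrals*, Ann. Inst. H. Poincaré Anal. Non Linéaire 11 (1994).
- [T2] N. Trudinger, *On new isoperimetric inequalities and symmetrization*, J. Reine Angew. Math. 488 (1997).
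- [TW] N. Trudinger, X.-J. Wang, *Hessian measures II*, Ann. of Math. 150 (1999).
- [Ts] K. Tso, *On symmetrization and Hessian equations*, J. Analyse Math. 52 (1989).
- [W] X.-J. Wang, *A class of fully nonlinear elliptic equations and related functionals*, Indiana Univ. Math. J. 43 (1994).
- [WY] Y. Wang, S. Yang, *Smooth exterior potentials for a gradient-weighted Hessian equation*, arXiv:2611.30948.
- [X] L. Xiao, *Generalized Minkowski inequality via degenerate Hessian equations on exterior domains*, arXiv preprint (2022).

Further preprints from 2026:

- [P1] *The quermassintegral inequalities for k-convex spiral-star-shaped domains*, arXiv:2610.35394.
- [P2] *Alexandrov–Fenchel inequalities for closed axisymmetric hypersurfaces*, arXiv:2610.15311.
- [P3] *Higher-order Minkowski inequalities via gradient-weighted Hessian potentials*, arXiv:2611.30919.
- [P4] *Minkowski inequality for mean-convex spheres*, arXiv:2612.04335.
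- [P5] *Minkowski inequality for surfaces*, arXiv:2612.06212.
- [P6] *Mean width and the Minkowski inequality for closed embedded surfaces*, arXiv:2612.11337.
- [P7] *A Brunn–Minkowski inequality and convexity for the 2-Hessian eigenvalue in convex domains*, arXiv:2609.09175.
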